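\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\epsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\GK}{\operatorname{GKdim}}

\begin{document}

\title{Primitive ideals in quantum groups and strata of conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the specialization at a root of unity of odd order of any primitive quotient of the quantum group $U_q(\g)$ is supported on the closure of a single conjugacy class in the corresponding algebraic group $G$. The class can vary with the specialization, but it stays in one stratum of the Lusztig partition of $G$. This stratum can be read off from the character of a highest weight module and is detected by Whittaker models. Every stratum occurs.
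\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected simply connected simple algebraic group over $\C$, $\g$ its Lie algebra and $W$ its Weyl group. Three classical theorems tie the primitive ideals of $U(\g)$ to nilpotent orbits. The associated variety of a primitive ideal $I$ is the closure of one orbit (see \cite{BB,J2}). All orbits occur, and the Springer representation of the orbit is generated by the leading term of the character of any simple highest weight module with annihilator $I$ (see \cite{BV,Ho,J1}). Finally, the orbit is detected by the generalized Whittaker modules attached to Slodowy slices (see \cite{Gi,Lo1,Ma,Pr}). In this paper we prove analogues of the three theorems for the quantum group $U=U_q(\g)$ with transcendental $q$.

The primitive ideals of $U$ were studied by Joseph and Letzter \cite{JL,J3}. The usual filtrations of $U$ have noncommutative graded algebras, so the definition of the associated variety does not carry over. Instead we specialize $q$ to a root of unity of odd order $\ell$. By \cite{DKP} the algebra then becomes finite over a central subalgebra whose spectrum covers the big cell $G_0\subset G$, and each of its quotients has a support in $G_0$. We show that for a primitive ideal $J$ this support is $\overline{\cO}\cap G_0$, where $\cO$ is a single conjugacy class, and that $\dim\cO$ is the Gelfand--Kirillov dimension of $U/J$.

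The class $\cO$ is not an invariant of $J$. In type $E_8$ there is an ideal for which it is unipotent at some specializations and semisimple at others (Example \ref{exE8}). It turns out that the invariant is the stratum containing $\cO$ in the partition of $G$ introduced by Lusztig \cite{L2}. We recall this partition in Section \ref{lus}. The strata are labeled by irreducible representations of $W$, and the label of the stratum of $J$ is generated by the leading term of the character of a simple highest weight module with annihilator $J$. When the class changes, the multiplicity $m$ along it changes so that the number
\begin{equation}\label{cons}
m\,\ell^{-\dim\cO}\deg\cO
\end{equation}
stays the same. Here $\deg\cO$ measures the growth of the $G$--module $\C[\overline\cO]$. These statements form Theorem \ref{main}. In Theorem \ref{real} we show that every conjugacy class occurs. In particular, one obtains the strata without unipotent classes, which have no counterpart for $U(\g)$.

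In \cite{S3} Sevostyanov associated to each stratum a transversal slice $\Sigma$ which meets all classes of the stratum and has complementary dimension. It is built from a conjugacy class in $W$ and replaces the Slodowy slice. In Section \ref{whit} we define Whittaker models using a minimal length element of that class. If $J$ has such a model, then
$$
\GK U/J\geq\operatorname{codim}\Sigma .
$$
The ideals which have a model and for which equality holds are exactly those belonging to the stratum (Theorem \ref{whth}). Our models are defined by Feigin's homomorphism. We do not compare them with modules over the q-W algebras of \cite{S2}, and we do not treat roots of unity of even order.

The passage to roots of unity is modeled on Premet's use of reduction modulo $p$ in \cite{Pr}. The proof of irreducibility adapts an argument of Vogan and Losev \cite{Vo,Lo2}, which relies on the boundary of an orbit having codimension at least two. To apply it we compare the growth of the multiplicities of the adjoint action before and after specialization. Harish-Chandra bimodules at a fixed root of unity and their supports are studied in \cite{Vu}. Highest weight modules twisted by elements of the maximal torus were used by Mudrov and his collaborators to quantize semisimple classes (see, e.g., \cite{AM}).

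\section{Notation}\label{not}

Fix a maximal torus $T\subset G$ with Lie algebra $\ft$ and opposite Borel subgroups $B_\pm=TN_\pm$. Put $G_0=B_+B_-$. Let $\Phi\supset\Phi_+$ be the roots of $G$ and of $B_+$, $\alpha_i$ the simple roots, $Q\subset P$ the root and the weight lattices, and $P_+$ the set of dominant weights. Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots. We identify $\ft$ and $\ft^*$ by the invariant form for which $(\alpha,\alpha)=2$ for short roots. The function
$$
\|\mu\|=\max_{w\in W}\langle w\mu,2\rho^\vee\rangle
$$
is a norm on $P$. It is additive on $P_+$, and for $\nu\in P_+$ it is the height of $\nu-w_0\nu$.

For a field $\F\supset\C(q)$ let $U_\F$ be the quantum group with the standard generators $E_i$, $F_i$, $K_\mu$, $\mu\in P$, and root vectors $E_\beta,F_\beta$, $\beta\in\Phi_+$. We write $K_i=K_{\alpha_i}$ and use the coproduct for which
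$$
\ad(E_i)u=E_iu-K_iuK_i^{-1}E_i,\qquad \ad(F_i)u=(F_iu-uF_i)K_i .
$$
The subalgebra generated by the $E_i$ and the $K_\mu$ is denoted by $U^{\geq0}_\F$. For $t\in T(\F)$ let $L(t)$ be the simple module generated by a vector $v_+$ with $E_iv_+=0$ and $K_\mu v_+=\mu(t)v_+$. Characters of highest weight modules are normalized to have highest term $1$. We denote by $V(\nu)$ the simple finite--dimensional module of highest weight $\nu\in P_+$, both for $G$ and (of type 1) for $U_\F$. Let $A_\F\subset U_\F$ be the sum of the finite--dimensional $\ad$--submodules.

\begin{proposition}[\cite{JL,J3}]\label{JL}
The subspace $A_\F$ is a noetherian subalgebra. It contains $K_{-2\mu}$ for $\mu\in P_+$, and each $E_i$ and $F_i$ lies in $A_\F K_\mu$ for some $\mu$. If $\F$ is algebraically closed, every primitive ideal of $U_\F$ is the annihilator of some $L(t)$.
\end{proposition}

We write $U$ for the quantum group over the algebraic closure of $\C(q)$. This field is abstractly isomorphic to $\C$, so our results cover complex transcendental values of $q$ as well. Let $J\subset U$ be the annihilator of $L=L(t)$. The element $t$ is defined over the function field of a smooth complex curve $\mathcal C$, on which $q$ is a nonconstant function. The annihilator of $L(t)$ commutes with field extensions, and we denote it by $J$ over any field of definition.

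Call a point $x\in\mathcal C$ \emph{admissible} if $t:\mathcal C\dashrightarrow T$ is regular at $x$ and $\e=q(x)$ is a root of unity of odd order $\ell>1$, with $\ell$ prime to $3$ in type $G_2$. The condition on $t$ excludes only finitely many points. For admissible $x$ let $R$ be the completed local ring at $x$, $\hbar$ a uniformizer, and $\F$ the fraction field of $R$. Let $U_R$ be the $R$--subalgebra generated by $E_i,F_i,K_\mu$, and $U_R^{\rm res}$ Lusztig's form with divided powers. Put $A_R=U_R\cap A_\F$. Reductions modulo $\hbar$ are marked by the subscript $\e$. The \emph{specialization} of $U/J$ at $x$ is the algebra
$$
U_x(J)=U_R/\bigl((U_R\cap J)+\hbar U_R\bigr).
$$

\begin{proposition}[\cite{DK,DKP,DP}]\label{Z0}
The elements $E_\beta^\ell$, $F_\beta^\ell$, $K_\mu^\ell$ generate a central Hopf subalgebra $Z_0\subset U_\e$, over which $U_\e$ is finite. One has
$$
\operatorname{Spec}Z_0=\{(b_+,b_-)=(n_+h,n_-h^{-1}):n_\pm\in N_\pm,\ h\in T\}\subset B_+\times B_-
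$$
as algebraic groups, and $K_\mu^\ell=\mu(h)$. The algebra of functions of $b_-$ is generated by the $E_\beta^\ell$ and $K_\mu^\ell$, and that of $b_+$ by the $F_\beta^\ell$ and $K_\mu^\ell$. The map $\pi(b_+,b_-)=b_+b_-^{-1}$ is a finite covering of $G_0$.
\end{proposition}

\begin{proposition}[\cite{BK,BR,LTV,Ta}]\label{REA}
The adjoint action of $U_R^{\rm res}$ preserves $U_R$ and $A_R$. The algebra $A_\e\subset U_\e$ contains $\pi^*\C[G]$ and is a finitely generated module over it. The action of $U^{\rm res}_\e$ on $\pi^*\C[G]$ is the pullback, under the quantum Frobenius map, of the conjugation action of $G$.
\end{proposition}

We identify $\C[G]$ with $\pi^*\C[G]$. All integrable modules below are of type 1. Let $L_\e(\nu)$ be the simple $U_\e^{\rm res}$--module and $V_R(\nu)$ the Weyl module over $R$ of highest weight $\nu$. The Frobenius pullback of a $G$--module $X$ is denoted by $X^{\rm Fr}$.

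\begin{proposition}[\cite{L1,APW,An}]\label{St}
If $\nu_0$ is $\ell$--restricted and $\nu_1\in P_+$, then $L_\e(\nu_0+\ell\nu_1)=L_\e(\nu_0)\otimes V(\nu_1)^{\rm Fr}$. The module ${\rm St}=V_R((\ell-1)\rho)$ is projective among integrable $U_R^{\rm res}$--modules.
\end{proposition}

Projectivity over $R$ follows from projectivity over $\C$ because $R$ is complete. Thus an integrable module $X$ which is free of finite rank over $R$ is a quotient of the projective module $\Pi(X)={\rm St}^*\otimes{\rm St}\otimes X$.

\section{The Lusztig partition}\label{lus}

In this section we recall the definition of the strata and express their labels in terms of equivariant multiplicities.

Let $g=su$ be the Jordan decomposition of $g\in G$, with $s\in T$. The group $H=Z_G(s)$ is connected. Denote its root system by $\Phi_H$, its Weyl group by $W_H$, and put $N_H=H\cap N_+$. Let $\mathsf S_u$ be the Springer representation of $W_H$ attached to $u$ and the trivial local system, normalized so that $\mathsf S_1$ is the sign representation. It occurs with multiplicity one in the lowest degree of $\C[\ft]$ in which it occurs at all. The $W$--module generated by this copy is irreducible and is denoted by $\phi_G(g)$. The \emph{strata} are the fibers of $\phi_G$.

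\begin{proposition}[{\cite[Theorem 2.2]{L2}, \cite[Theorem 5.2]{S3}}]\label{LS}
To each stratum $\mathcal G$ one can attach a conjugacy class in $W$ with the following properties. If $w$ has minimal length in this class, then $\mathcal G$ is the union of the classes of smallest dimension among those meeting $B_+wB_+$. This dimension equals the codimension of a transversal slice $\Sigma_{\mathcal G}$, which is associated to the class of $w$ and meets every class in $\mathcal G$.
\end{proposition}

Proposition \ref{LS} is used only in Section \ref{whit}.

The torus $T$ acts on $N_+s$ by conjugation and contracts it to $s$. Let $Y\subset N_+s$ be a closed irreducible $T$--stable subvariety. There is a nonzero homogeneous polynomial $p_Y\in\C[\ft]$ such that, for real strictly dominant $\xi\in\ft$ and $\tau\to+0$,
$$
\ch\C[Y](e^{\tau\xi})\sim\tau^{-\dim Y}\,p_Y(\xi)\prod_{\beta\in\Phi_+}\beta(\xi)^{-1}.
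$$
For a finitely generated equivariant module, the leading term is the sum of these terms over the components of maximal dimension of the support, weighted by multiplicities.

\begin{lemma}\label{orb}
Let $\cO$ be the class of $su$. Then $\cO\cap N_+s$ has pure dimension $\frac12\dim\cO$. The polynomials $p_Y$ of the closures $Y$ of its components span the lowest degree copy of $\mathsf S_u$. In particular, any nonzero linear combination of them generates the $W$--module $\phi_G(su)$.
\end{lemma}

\begin{proof}
Conjugation gives a $T$--equivariant isomorphism $N_+\times^{N_H}N_Hs\to N_+s$. It identifies $\cO\cap N_+s$ with $N_+\times^{N_H}(\cO_u\cap N_H)s$, where $\cO_u$ is the class of $u$ in $H$. The components $Y'$ of $\cO_u\cap N_H$ have dimension $\frac12\dim\cO_u$ by \cite{Sp}, which gives the first statement. As a $T$--variety, the corresponding $Y$ is $(N_+/N_H)\times\overline{Y'}$. Hence $p_Y$ is the Joseph polynomial of the orbital variety $Y'$ of $H$. These polynomials span the stated copy of $\mathsf S_u$ by \cite{Ho,J1}.
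\end{proof}

\section{Growth of equivariant modules}\label{gro}

In this section we show how the multiplicities of an equivariant module over $\C[G]$ determine the dimension of its support and a weighted sum of its generic ranks.

Let $X$ be an integrable module over $G$, $U_\F$ or $U_\e^{\rm res}$. Define $\gamma_X(n)$ to be the sum of the dimensions of its composition factors, counted with multiplicity, whose highest weights $\nu$ satisfy $\|\nu\|\leq n$. This function is additive in short exact sequences. In the first two cases $X$ is semisimple, and $\gamma_X(n)$ is the dimension of the sum $X_{\leq n}$ of the corresponding isotypic components. If $X$ is a module algebra, then $X_{\leq n}X_{\leq m}\subset X_{\leq n+m}$.

Let $\cO$ be a conjugacy class. By \cite{Po,Gr} the graded algebra of $\C[\overline\cO]$ for this filtration is finitely generated and has Krull dimension $\dim\cO$. Its component of degree zero is $\C$. Therefore the limit
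$$
\deg\cO=\lim_{n\to\infty}n^{-\dim\cO}\,\gamma_{\C[\overline\cO]}(n)
$$
exists and is positive.

\begin{lemma}\label{class}
If $\mathcal F$ is a finitely generated $G$--equivariant $\C[\overline\cO]$--module of generic rank $r$, then $n^{-\dim\cO}\gamma_{\mathcal F}(n)$ tends to $r\deg\cO$.
\end{lemma}

\begin{proof}
Choose $r$ elements which are linearly independent over $\C[\overline\cO]$. They lie in some $\mathcal F_{\leq c}$, so $\gamma_{\mathcal F}(n+c)\geq r\gamma_{\C[\overline\cO]}(n)$. This gives the lower bound.

Now write $\mathcal F$ as a quotient of $V\otimes\C[\overline\cO]$, where $V$ is a finite--dimensional $G$--module. For some $c'$ one has $(V\otimes\C[\overline\cO])_{\leq n}\subset V\otimes\C[\overline\cO]_{\leq n+c'}$ for all $n$. Together with the lower bound applied to the kernel, which has rank $\dim V-r$, this gives the upper bound.
\end{proof}

By an \emph{equivariant module} we now mean a finitely generated $\C[G]$--module $X$ in the category of integrable $U_\e^{\rm res}$--modules. Its support is $G$--stable. If $\cO$ is open in the support, we denote by $\rk_\cO X$ the length of $X$ at the generic point of $\cO$. For classes outside the support we put $\rk_\cO X=0$.

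\begin{proposition}\label{asym}
Let $X$ be an equivariant module supported on finitely many classes, all of dimension at most $D$. Then $X$ has a finite filtration with quotients $L_\e(\nu_0)\otimes\mathcal F^{\rm Fr}$. Here $\nu_0$ is restricted, and $\mathcal F$ is a finitely generated $G$--equivariant $\C[\overline\cO]$--module for a class $\cO$ in the support. Moreover,
\begin{equation}\label{as}
\lim_{n\to\infty}n^{-D}\gamma_X(n)=\ell^{-D}\sum_{\dim\cO=D}\rk_\cO X\cdot\deg\cO .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{St}, the tensor product of a semisimple $U^{\rm res}_\e$--module with a Frobenius pullback is semisimple. Hence the socle series of $X$ as a $U_\e^{\rm res}$--module consists of $\C[G]$--submodules. It exhausts $X$, so it is finite.

Each quotient of this series has the form $\bigoplus_{\nu_0}L_\e(\nu_0)\otimes\mathcal F_{\nu_0}^{\rm Fr}$. The functors $\mathcal F\mapsto L_\e(\nu_0)\otimes\mathcal F^{\rm Fr}$ are fully faithful, and there are no morphisms between their images for different $\nu_0$. So each $\mathcal F_{\nu_0}$ is a $G$--equivariant $\C[G]$--module. It is killed by a product of ideals of closures of classes in the support, and we refine the filtration accordingly.

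For $X=L_\e(\nu_0)\otimes\mathcal F^{\rm Fr}$ we have
$$
\gamma_X(n)=\dim L_\e(\nu_0)\cdot\gamma_{\mathcal F}\bigl((n-\|\nu_0\|)/\ell\bigr).
$$
Both sides of (\ref{as}) are additive, so it follows from Lemma \ref{class}.
\end{proof}

\section{The stratum of a primitive ideal}\label{str}

In this section we fix $L=L(t)$, its annihilator $J$ and an admissible point $x$. Put
$$
\cB_\F=A_\F/(A_\F\cap J),\qquad \cB=A_R/(A_R\cap J),\qquad \cB_\e=\cB/\hbar\cB .
$$
The lattice $M=U_Rv_+\subset L$ has weight spaces which are free of finite rank over $R$. Hence $M_\e$ has the same character as $L$. It is a module over $U_x(J)$ and over $\cB_\e$.

The elements $K_{-2\mu}\in A_\F$ separate the weight spaces of $L$. By Proposition \ref{JL} it follows that $L$ is simple over $A_\F$, and so $\cB_\F$ is a prime noetherian algebra.

Let $L^{\leq n}$ be the sum of the weight spaces whose depth below $v_+$ has height at most $n$. We write $\gamma=\gamma_{\cB_\F}$ and $\cB_{\leq n}=\cB\cap(\cB_\F)_{\leq n}$. The next lemma is a form of Joseph's inequality for the Gelfand--Kirillov dimension of highest weight modules.

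\begin{lemma}\label{faith}
The restriction map $(\cB_\F)_{\leq n}\to\Hom(L^{\leq n},L^{\leq2n})$ is injective. In particular, $\cB_{\leq n}$ is free of finite rank over $R$.
\end{lemma}

\begin{proof}
The kernel is graded and stable under all $\ad(E_i)$. If it is nonzero, it contains a highest weight vector $b$ of a submodule $V\simeq V(\nu)$ with $\|\nu\|\leq n$. The space $V$ is spanned by the elements $\ad(F_{i_1})\cdots\ad(F_{i_k})b$ with $k\leq\|\nu\|$. If $a$ kills $L^{\leq m}$, then $\ad(F_i)a$ kills $L^{\leq m-1}$. Thus $Vv_+=0$. Since $V$ is $\ad$--stable, $VL=U_\F Vv_+=0$, a contradiction.

The last statement holds because $\cB$ preserves $M$.
\end{proof}

\begin{lemma}\label{comp}
There is a constant $C$ such that $\gamma(n)\leq\gamma_{\cB_\e}(n)\leq\gamma(n+C)$ for all $n$.
\end{lemma}

\begin{proof}
The module $\cB_\e$ is the union of its submodules $\cB_{\leq n}/\hbar\cB_{\leq n}$. Such a submodule has dimension $\gamma(n)$, and its weights have norm at most $n$. This gives the first inequality.

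Suppose that $L_\e(\nu)$ is a composition factor of the reduction of the torsion--free module $X=\cB_{\leq m}/\cB_{\leq n}$, $m>n$. The surjection of the projective module $\Pi(V_R(\nu))$ onto $L_\e(\nu)$ lifts to a nonzero map into $X$. The weights of $\Pi(V_R(\nu))$ have norm at most $\|\nu\|+C$, where $C=2(\ell-1)\|\rho\|$. The constituents of $X\otimes\F$ have highest weights of norm greater than $n$. Hence $n<\|\nu\|+C$, and the second inequality follows.
\end{proof}

In particular, $\gamma_{\cB_\e}(0)$ is finite, so the image of $\C[G]^G$ in $\cB_\e$ is finite--dimensional. Therefore the support of the equivariant module $\cB_\e\neq0$ is a finite union of classes. Let $D$ be its dimension. By Proposition \ref{asym} and Lemma \ref{comp},
\begin{equation}\label{degJ}
\deg J:=\lim_{n\to\infty}n^{-D}\gamma(n)=\ell^{-D}\sum_{\dim\cO=D}\rk_\cO\cB_\e\cdot\deg\cO>0 .
\end{equation}
The function $\gamma$ does not depend on $x$, and so neither do $D$ and $\deg J$.

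\begin{proposition}\label{irr}
The support of $\cB_\e$ is the closure of a single conjugacy class.
\end{proposition}

\begin{proof}
Choose a class $\cO$ of dimension $D$ in the support, and let $\partial$ be its complement in the support. This is a closed $G$--stable set. Let $\mathfrak z\subset A_R$ be the preimage of the ideal of $A_\e$ generated by the ideal of $\partial$. Define
$$
\cB^{(k)}=\{b\in\cB:\ \mathfrak z^Nb\subset\hbar^k\cB\ \text{for some }N\},\qquad k\geq0 .
$$
The ideal $\mathfrak z$ is two--sided and $U^{\rm res}_R$--stable, and so is each $\cB^{(k)}$. These ideals decrease, and $b\in\cB^{(k)}$ if and only if $\hbar b\in\cB^{(k+1)}$.

First we show that $I=\bigcap_k\cB^{(k)}$ is zero. Otherwise, by Goldie's theorem, the ideal $I\otimes\F$ of $\cB_\F$ contains a regular element, say in $(\cB_\F)_{\leq c}$. Then $I\cap\cB_{\leq n}$ has rank at least $\gamma(n-c)$. Since $\cB/I$ is torsion--free, the reduction of $I\cap\cB_{\leq n}$ embeds into $X=\cB^{(1)}/\hbar\cB$. Thus $\gamma_X(n)\geq\gamma(n-c)$. But $X$ is a submodule of $\cB_\e$ supported on $\partial$. By (\ref{as}) and (\ref{degJ}), the limit of $n^{-D}\gamma_X(n)$ is strictly less than $\deg J$. This is a contradiction.

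Next consider $\mathcal E=\Gamma(G\setminus\partial,\cB_\e)$. It is a finitely generated $\C[G]$--module supported on $\overline\cO$. Indeed, by Proposition \ref{asym} the restriction of $\cB_\e$ to $G\setminus\partial$ has a finite filtration whose quotients are vector bundles on $\cO$. Conjugacy classes have even dimension, so $\overline\cO\setminus\cO$ has codimension at least two in $\overline\cO$. Hence the sections of such a bundle form a finitely generated $\C[\overline\cO]$--module.

The quotient $\mathcal N_k=\cB^{(k)}/\cB^{(k+1)}$ is an $A_\e$--module. It has no nonzero sections supported on $\partial$, by the definition of $\cB^{(k+1)}$ and because $A_R/\hbar^{k+1}A_R$ is noetherian. The kernel and the cokernel of the map $\hbar^k:\cB_\e\to\mathcal N_k$ are supported on $\partial$. We obtain embeddings $\mathcal N_k\subset\mathcal E$, under which the maps $\hbar:\mathcal N_k\to\mathcal N_{k+1}$ become inclusions. This ascending chain stabilizes. So there is $k_0$ such that $\cB^{(k+1)}=\hbar\cB^{(k)}+\cB^{(k+2)}$ for all $k\geq k_0$. By iteration,
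\begin{equation}\label{stab}
\cB^{(k_0+1)}=\hbar\cB^{(k_0)}+\cB^{(j)}\qquad\text{for all }j>k_0 .
\end{equation}

Now let $\Pi$ be a projective integrable module of finite rank over $R$, and put $\mathcal H_k=\Hom(\Pi,\cB^{(k)})$. The $R$--module $\mathcal H_0$ is finitely generated by Lemma \ref{faith}, and $\bigcap_k\mathcal H_k=0$ because $I=0$. Since $R$ is complete, Chevalley's lemma gives $\mathcal H_j\subset\hbar\mathcal H_0$ for large $j$. By (\ref{stab}) and projectivity, $\mathcal H_{k_0+1}=\hbar\mathcal H_{k_0}+\mathcal H_j\subset\hbar\mathcal H_0$.

Every element of $\cB^{(k_0+1)}$ lies in the image of such a $\Pi$, so $\cB^{(k_0+1)}\subset\hbar\cB$. Hence $\cB_\e$ has a finite filtration by quotients of $\mathcal N_0,\ldots,\mathcal N_{k_0}$. All of them are supported on $\overline\cO$. This completes the proof.
\end{proof}

We can now prove the main theorem. As in Section \ref{lus}, we define the \emph{leading term} $p_L\in\C[\ft]$ and the integer $d$ by
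$$
\ch L(e^{\tau\xi})\sim\tau^{-d}\,p_L(\xi)\prod_{\beta\in\Phi_+}\beta(\xi)^{-1},\qquad\tau\to+0 .
$$
The existence of such an expansion will be seen in the proof.

\begin{theorem}\label{main}
Let $J\subset U$ be a primitive ideal and $L=L(t)$ a simple module with annihilator $J$. For every admissible point $x$ there is a unique conjugacy class $\cO_x\subset G$ such that
$$
\pi\bigl(\Supp U_x(J)\bigr)=\overline{\cO}_x\cap G_0 .
$$
It has the following properties.
\begin{enumerate}
\item $\dim\cO_x=\GK U/J=2d$.
\item The $W$--module generated by $p_L$ is irreducible and is isomorphic to $\phi_G(g)$ for $g\in\cO_x$. Hence all classes $\cO_x$ lie in one stratum $\mathcal G(J)$, which depends only on $J$.
\item The multiplicity $m=\rk_{\cO_x}\cB_\e$ satisfies $m\,\ell^{-\dim\cO_x}\deg\cO_x=\deg J$. In particular, the number (\ref{cons}) does not depend on $x$.
\end{enumerate}
\end{theorem}

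\begin{proof}
Let $\cO=\cO_x$ be the class given by Proposition \ref{irr}, so that $\dim\cO=D$. Statement (3) is (\ref{degJ}).

The central elements $E_\beta^\ell$ kill $M_\e$, and $K_\mu^\ell$ acts on it by $\mu(t(x)^\ell)$. By Proposition \ref{Z0}, $\pi$ identifies the subvariety defined by these conditions with $N_+s$, where $s=t(x)^{2\ell}$. Thus $M_\e$ is a finitely generated graded $\C[N_+s]$--module, where the degrees in $\C[N_+s]$ are multiplied by $\ell$. It follows that the expansion of $\ch L$ exists, that $d=\dim\Supp M_\e$, and that
\begin{equation}\label{pL}
p_L=\ell^{-d}\sum_Y(\rk_YM_\e)\,p_Y .
\end{equation}
Here $Y$ runs over the components of dimension $d$ of $\Supp M_\e$.

We have $\dim L^{\leq n}=O(n^d)$, so $D\leq2d$ by Lemma \ref{faith} and (\ref{degJ}). On the other hand, $M_\e$ is a $\cB_\e$--module, so its support lies in $\overline\cO\cap N_+s$. Applying Lemma \ref{orb} to the classes in $\overline\cO$, we get $2d\leq D$. Hence $2d=D$, and each $Y$ in (\ref{pL}) is the closure of a component of $\cO\cap N_+s$. By Lemma \ref{orb}, $p_L$ generates $\phi_G(g)$ for $g\in\cO$.

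The set $\pi(\Supp U_x(J))$ is the intersection with $G_0$ of the zero set of the annihilator of $U_x(J)$ in $\C[G]$. This zero set is $G$--stable by Proposition \ref{REA}. It is contained in $\overline\cO$, because there is a homomorphism $\cB_\e\to U_x(J)$. It contains $\Supp M_\e$, which meets $\cO$. So it equals $\overline\cO$. Every class meets $G_0$, which gives uniqueness.

In particular, $\cO_x$ depends only on $J$ and $x$, while $p_L$ does not depend on $x$. Two highest weights with the same annihilator have common admissible points on a common curve. This proves (2).

It remains to compute $\GK U/J$. Specialization can only decrease the dimension of the span of the words of length at most $n$ in the generators. Hence $\GK U/J\geq\GK U_x(J)=D$.

Conversely, by Proposition \ref{JL} such a word lies in $(A_\F)_{\leq cn}K_\mu$ with $\|\mu\|\leq cn$, where $c$ is a constant. For a sufficiently large constant $c'$ we can write $K_\mu=K_{-2\mu'}K_{\mu_0}K_{2c'n\rho}$. Here $\mu_0$ belongs to a fixed set of representatives of $P/2P$, and $\mu'\in P_+$ has norm $O(n)$. The element $K_{-2\mu'}$ is a product of $O(n)$ elements $K_{-2\omega}$ with $\omega$ fundamental, so it lies in $(A_\F)_{\leq O(n)}$. Thus, modulo $J$, the words of length at most $n$ span a space of dimension at most $|P/2P|\,\gamma(O(n))=O(n^D)$. This completes the proof.
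\end{proof}

\section{Realization of conjugacy classes}\label{rea}

In this section we show that every conjugacy class is of the form $\cO_x$. For this we compare highest weight modules over $U$ with highest weight modules over the Lie algebra of a centralizer.

Let $\sigma\in T$, $H=Z_G(\sigma^2)$ and $\h=\operatorname{Lie}H$. Let $\rho_H$ be the half sum of the roots in $\Phi_H\cap\Phi_+$. For $\lambda\in\ft^*$ denote by $L_H(\lambda)$ the simple $\h$--module of highest weight $\lambda-\rho_H$. For rational $\lambda$ define $t_\lambda$ by
$$
\mu(t_\lambda)=\mu(\sigma)\,q^{(\mu,\lambda-\rho)},\qquad\mu\in P .
$$

\begin{proposition}\label{luna}
One has $\ch L(t_\lambda)=\ch L_H(\lambda)\prod_{\beta\in\Phi_+\setminus\Phi_H}(1-e^{-\beta})^{-1}$.
\end{proposition}

For $\sigma=1$ this is well known (see \cite{EK}). The proof below splits off a Weyl algebra, as in Losev's decomposition theorem \cite{Lo1}.

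\begin{proof}
We work over $\C((\tau))$ with $q=\exp\tau^2$. Enlarge the Cartan part of the quantum group to $\mathcal D[\tau^{-1}]$, where $\mathcal D=\C[h_\mu][[\tau]]$, the $h_\mu$ depend linearly on $\mu\in\ft^*$, and
$$
K_\mu=\mu(\sigma)\exp(\tau^2h_\mu).
$$
Put $n_\beta=2$ for $\beta\in\Phi_H$ and $n_\beta=1$ for the other roots. For $\beta\in\Phi_+$ let
$$
y_\beta=\tau^{-n_\beta}(q-q^{-1})E_\beta,\qquad y_{-\beta}=\tau^{-n_\beta}(q-q^{-1})F_\beta .
$$
Then $[h_\mu,y_\beta]=(\mu,\beta)y_\beta$. Let $\mathcal A$ be the $\mathcal D$--span of the ordered monomials in the $y_\beta$.

We first check that $\mathcal A$ is an algebra. By \cite[\S12]{DP}, the ordered monomials in $(q-q^{-1})E_\beta$, $(q-q^{-1})F_\beta$ and $K_\mu$ span a form of the quantum group at $q=1$ which is commutative modulo $q-1$. Therefore
\begin{equation}\label{comm}
[y_\beta,y_{\beta'}]=\sum_{\mathbf m}\tau^{\,2-n_\beta-n_{\beta'}+n(\mathbf m)}\,c_{\mathbf m}\,\mathbf m .
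\end{equation}
Here $\mathbf m$ runs over ordered monomials of weight $\beta+\beta'$, $n(\mathbf m)$ is the sum of the numbers $n_\alpha$ over the factors of $\mathbf m$, and $c_{\mathbf m}\in\mathcal D$ is constant modulo $\tau$.

If $\beta+\beta'\neq0$, then $n(\mathbf m)\geq1$. If in addition $\beta,\beta'\in\Phi_H$, then $n(\mathbf m)\geq2$, because $\beta+\beta'$ is trivial on $\sigma^2$ and so is not a root outside $\Phi_H$. Thus no negative powers of $\tau$ occur for $\beta+\beta'\neq0$.

For $\beta'=-\beta$ the commutator is a unit times $\tau^{2-2n_\beta}(K_\beta-K_\beta^{-1})$. This element lies in $\mathcal D$. Modulo $\tau$ it is a nonzero constant if $\beta\notin\Phi_H$, and a nonzero multiple of $h_\beta$ if $\beta\in\Phi_H$. So all straightening relations have coefficients in $\mathcal D$. Straightening terminates by the filtration of \cite[\S1.7]{DK}, and hence $\mathcal A$ is an algebra.

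Next we identify $\mathcal A_0=\mathcal A/\tau\mathcal A$. By (\ref{comm}), the span $V$ of the $y_\beta$ with $\beta\notin\Phi_H$ generates a Weyl algebra $\mathcal W\subset\mathcal A_0$. Let $\mathfrak s\simeq\mathfrak{sp}(V)$ be the space of symmetrized quadratic elements of $\mathcal W$. Let $\mathfrak k$ be the span of the $h_\mu$ and of the $y_\beta$ with $\beta\in\Phi_H$. Again by (\ref{comm}), $[\mathfrak k,V]\subset V$ and $\mathfrak k\oplus\mathfrak s$ is a Lie algebra.

For $a\in\mathfrak k$ there is a unique $a^\flat\in\mathfrak s$ such that $\tilde a=a-a^\flat$ commutes with $V$. The elements $\tilde a$ form a Lie algebra isomorphic to $(\mathfrak k\oplus\mathfrak s)/\mathfrak s$. With respect to the $\tilde h_\mu$ it has one--dimensional root spaces indexed by $\Phi_H$, and each pair of opposite root spaces generates a copy of $\mathfrak{sl}_2$. Its radical therefore contains no root space and is central. So this Lie algebra is isomorphic to $\h$, with $\tilde h_\mu$ corresponding to $\mu$. The basis of ordered monomials now gives
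$$
\mathcal A_0=U(\h)\otimes\mathcal W .
$$

Let $\widehat{\mathcal A}$ be the $\tau$--adic completion of $\mathcal A$, and put $\mathcal A'=U([\h,\h])\otimes\mathcal W$. The Hochschild cohomology $HH^2(\mathcal A',\mathcal A_0)$ vanishes, by Whitehead's lemma and because $HH^*(\mathcal W)=\C$. Hence the inclusion $\mathcal A'\subset\mathcal A_0$ lifts to a homomorphism $\varphi:\mathcal A'\to\widehat{\mathcal A}$ preserving the $Q$--grading.

Let $\tilde h'_\mu$ be the component of $\tilde h_\mu$ in $[\h,\h]$. The elements $z_\mu=h_\mu-\varphi(\tilde h'_\mu+h_\mu^\flat)$ have weight zero and commute with the image of $\varphi$, so they are central. Sending $\tilde h_\mu$ to $z_\mu$ for $\mu\perp\Phi_H$, we extend $\varphi$ to an isomorphism $\mathcal A_0[[\tau]]\simeq\widehat{\mathcal A}$. Under this isomorphism
$$
h_\mu=\tilde h_\mu+h_\mu^\flat+\zeta_\mu,\qquad\zeta_\mu\in\tau Z(U(\h))[[\tau]].
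$$
Here $\zeta_\mu$ is linear in $\mu$ and vanishes for $\mu\perp\Phi_H$.

Let $\mathcal S$ be the Fock module over $\mathcal W$ whose vacuum is killed by the $y_\beta$, $\beta\in\Phi_+\setminus\Phi_H$. The element $h_\mu^\flat$ acts on the vacuum by $-(\mu,\rho-\rho_H)$. For any $\lambda\in\ft^*$ the $\mathcal A_0$--module $L_H(\lambda)\otimes\mathcal S$ is simple. Extending the scalars in each of its weight spaces to $\C[[\tau]]$, we obtain an $\mathcal A$--module. By Nakayama's lemma, after inverting $\tau$ it is a simple highest weight module over the quantum group. It has the character stated in the proposition, and $K_\mu$ acts on its highest vector by
$$
\mu(\sigma)\,q^{(\mu,\lambda(\tau)-\rho)},\qquad(\mu,\lambda(\tau))=(\mu,\lambda)+\zeta_\mu(\lambda).
$$
Here $\zeta_\mu(\lambda)$ is the scalar by which $\zeta_\mu$ acts on $L_H(\lambda)$.

It remains to show that $\zeta_\mu=0$. Let $L_H(\lambda)$ be finite--dimensional and $\alpha\in\Phi_H$. By Weyl's formula, the Verma module with parameter $\lambda(\tau)+s_\alpha\lambda-\lambda$ occurs in the expansion of the character of our simple module. So it has the same central character. By the Harish-Chandra isomorphism, some $w\in W$ takes $\sigma^2q^{2\lambda(\tau)}$ to $\sigma^2q^{2(\lambda(\tau)+s_\alpha\lambda-\lambda)}$.

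Setting $\tau=0$ we find that $w$ fixes $\sigma^2$. Hence $w\in W_H$ and $w\lambda(\tau)=\lambda(\tau)+s_\alpha\lambda-\lambda$. Since $\lambda$ is regular for $W_H$, this forces $w=s_\alpha$, and then $(\alpha,\lambda(\tau))=(\alpha,\lambda)$. Thus $\zeta_\alpha$ vanishes on all simple finite--dimensional $\h$--modules, and so it is zero. This completes the proof.
\end{proof}

\begin{theorem}\label{real}
Every conjugacy class in $G$ equals $\cO_x$ for some primitive ideal $J\subset U$ and some admissible point $x$. In particular, the map $J\mapsto\mathcal G(J)$ is onto the set of strata.
\end{theorem}

\begin{proof}
Consider the class of $su$, where $s\in T$, and let $H=Z_G(s)$. By \cite{BV} there is $\lambda$ such that the associated variety of the annihilator of $L_H(\lambda)$ is the closure of the orbit of $\log u$. By Kazhdan--Lusztig theory, the character of $L_H(\lambda)$ depends only on the integral root system of $\lambda$ and on the values of $\lambda$ on its coroots. So we may take $\lambda$ rational. The leading term of $\ch L_H(\lambda)$ lies in $\mathsf S_u$ by \cite{Ho,J1}.

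Choose a positive integer $a$ with $a(\mu,\lambda-\rho)\in\mathbb Z$ for all $\mu\in P$. Choose $\ell>1$ prime to $6a$ and to the order of $Z(H)/Z(H)^\circ$. Then $s=s_1^\ell$ for some $s_1\in Z(H)$, and $Z_G(s_1)=H$. Take $\sigma\in T$ with $\sigma^2=s_1$, and let $L=L(t_\lambda)$. This module is defined over $\C(v)$, where $v^a=q$.

Let $x$ be a point at which $v$ is a primitive $\ell$-th root of unity. It is admissible, and $t_\lambda(x)^{2\ell}=s$. By the proof of Theorem \ref{main}, $\cO_x$ is the class of $su'$ for a unipotent $u'\in H$ such that $p_L\in\mathsf S_{u'}$. By Proposition \ref{luna}, $p_L\in\mathsf S_u$. The Springer correspondence is injective, so $u$ and $u'$ are conjugate in $H$.
\end{proof}

\begin{example}\label{exE8}
Let $G$ be of type $E_8$, $\sigma=1$, $\lambda=\rho/5$ and $q=v^5$. The integral roots of $\lambda$ are those of height divisible by $5$. They form a system $\Phi'$ of type $A_4+A_4$, for which $\lambda$ is regular and dominant. Hence $p_L$ is proportional to the product of the $20$ positive roots of $\Phi'$, and $\GK U/J=200$.

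If $v(x)^\ell=1$, then $t_\lambda(x)^{2\ell}=1$, and $\cO_x$ is the unipotent class $A_4+A_3$. Otherwise $t_\lambda(x)^{2\ell}$ has a centralizer with root system $\Phi'$, and $\cO_x$ is the semisimple class of this element. Both classes lie in the stratum attached to the Weyl group class $2A_4$ in the tables of \cite{S3}.
\end{example}

\section{Whittaker models and strictly transversal slices}\label{whit}

In this section we characterize $\mathcal G(J)$ without reference to roots of unity or to characters.

Let $U_i^{\geq0}$ be the quotient of the Hopf algebra $U^{\geq0}$ by the $E_j$, $j\neq i$, and $U^0$ its quotient by all $E_j$. The algebra $\mathbb T_i=U_i^{\geq0}[E_i^{-1}]$ is a quantum torus. For a reduced word $\mathbf i=(i_1,\ldots,i_n)$ of $w\in W$, the iterated coproduct gives a homomorphism
$$
U^{\geq0}\to\mathbb T_{\mathbf i}=\mathbb T_{i_1}\otimes\cdots\otimes\mathbb T_{i_n}\otimes U^0 .
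$$
This is a version of Feigin's homomorphism (see \cite{Be}). If $w$ is a Coxeter element, it sends each $E_i$ to an invertible monomial. This corresponds to the nondegenerate Whittaker condition of \cite{S1}.

We say that $J$ has a \emph{Whittaker model of type $\mathbf i$} if there is a nonzero $U^{\geq0}$--linear map from a $\mathbb T_{\mathbf i}$--module to a $U$--module killed by $J$. Equivalently, the module $\mathcal Q=(U/J)\otimes_{U^{\geq0}}\mathbb T_{\mathbf i}$ is nonzero.

\begin{proposition}\label{bru}
If $J$ has a Whittaker model of type $\mathbf i$, then $\overline\cO_x$ meets $B_+w^{-1}B_+$ for all but finitely many admissible $x$. If it has none, then $\overline\cO_x$ meets $B_+w^{-1}B_+$ for only finitely many admissible $x$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the coordinate ring of a sufficiently small affine open subset of $\mathcal C$. The module $\mathcal Q_\Lambda=(U_\Lambda/(U_\Lambda\cap J))\otimes_{U^{\geq0}_\Lambda}\mathbb T_{\mathbf i,\Lambda}$ is cyclic over $U_\Lambda\otimes_\Lambda\mathbb T_{\mathbf i,\Lambda}^{\rm op}$. This algebra has a filtration whose graded algebra is a localized quantum polynomial algebra \cite{DK}. By generic flatness (see \cite{ASZ}) we may shrink the open subset so that $\mathcal Q_\Lambda$ is free over $\Lambda$. It therefore suffices to show that, for admissible $x$, the fiber
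$$
\mathcal Q_x=U_x(J)\otimes_{U_\e^{\geq0}}\mathbb T_{\mathbf i,\e}
$$
is nonzero if and only if $\overline\cO_x$ meets $B_+w^{-1}B_+$.

Let $N_{-i}\subset N_-$ be the subgroup of the root $-\alpha_i$. By Proposition \ref{Z0}, the characters of $\C[B_-]\subset U_\e^{\geq0}$ on simple $\mathbb T_{\mathbf i,\e}$--modules are exactly the points of
$$
\Omega=(N_{-i_1}\setminus\{1\})\cdots(N_{-i_n}\setminus\{1\})\,T\subset B_-\cap B_+wB_+ .
$$
If $\mathcal Q_x\neq0$, then some point $(b_+,b_-)$ of $\Supp U_x(J)$ has $b_-\in\Omega$. The element $b_+b_-^{-1}$ then lies in $\overline\cO_x\cap B_+w^{-1}B_+$.

Conversely, let $g$ lie in this intersection. Conjugation by $B_+$ moves the point $g^{-1}B_+$ through the whole Schubert cell $B_+wB_+/B_+$. So we may assume that $g^{-1}\in\Omega B_+$. Then $g\in G_0$, and by Theorem \ref{main} there is a point $(b_+,b_-)\in\Supp U_x(J)$ above $g$. Since $b_-B_+=g^{-1}B_+$, we have $b_-\in\Omega$.

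The fiber of $U_x(J)$ at this point is a nonzero finite--dimensional right $U_\e^{\geq0}$--module. Hence $U_x(J)\otimes_{U_\e^{\geq0}}S\neq0$ for some simple $U_\e^{\geq0}$--module $S$ with character $b_-$. Let $S'$ be a simple $\mathbb T_{\mathbf i,\e}$--module with the same character.

The algebra $\C[B_-]$ acts on $S'^*\otimes S$ through the counit. So the $E_i$ generate a nilpotent algebra of operators on this module, and it has a one--dimensional submodule $\C_\chi$ killed by all $E_i$. By adjunction, $S$ is a quotient of $S'\otimes\C_\chi$. The latter is again a $\mathbb T_{\mathbf i,\e}$--module, obtained by twisting the action of the last tensor factor. Thus $U_x(J)\otimes_{U^{\geq0}_\e}(S'\otimes\C_\chi)\neq0$, and hence $\mathcal Q_x\neq0$.
\end{proof}

\begin{theorem}\label{whth}
Let $\mathcal G$ be a stratum, let $w$ and $\Sigma_{\mathcal G}$ be as in Proposition \ref{LS}, and let $\mathbf i$ be a reduced word of $w$. If a primitive ideal $J\subset U$ has a Whittaker model of type $\mathbf i$, then
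\begin{equation}\label{ineq}
\GK U/J\geq\operatorname{codim}\Sigma_{\mathcal G}.
\end{equation}
One has $\mathcal G(J)=\mathcal G$ if and only if $J$ has such a model and equality holds in (\ref{ineq}). Ideals with this property exist for every $\mathcal G$.
\end{theorem}

\begin{proof}
Every element of $W$ is conjugate to its inverse, so Proposition \ref{LS} applies to $w^{-1}$ as well.

Suppose that $J$ has a model. By Proposition \ref{bru} there are an admissible point $x$ and a class $\cO'\subset\overline\cO_x$ which meets $B_+w^{-1}B_+$. By Theorem \ref{main} and Proposition \ref{LS},
$$
\GK U/J=\dim\cO_x\geq\dim\cO'\geq\operatorname{codim}\Sigma_{\mathcal G}.
$$
If equality holds in (\ref{ineq}), then $\cO_x=\cO'$ and $\cO'\subset\mathcal G$. Hence $\mathcal G(J)=\mathcal G$.

Conversely, let $\mathcal G(J)=\mathcal G$. Then for every admissible $x$ the class $\cO_x$ meets $B_+w^{-1}B_+$ and has dimension $\operatorname{codim}\Sigma_{\mathcal G}$. There are infinitely many admissible points, so $J$ has a model by Proposition \ref{bru}, and equality holds in (\ref{ineq}). The last statement is Theorem \ref{real}. This completes the proof.
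\end{proof}

\begin{thebibliography}{99}

\bibitem{An} H. H. Andersen, The strong linkage principle for quantum groups at roots of 1, J. Algebra 260 (2003), 2--15.

\bibitem{APW} H. H. Andersen, P. Polo, K. Wen, Representations of quantum algebras, Invent. Math. 104 (1991), 1--59.

\bibitem{ASZ} M. Artin, L. W. Small, J. J. Zhang, Generic flatness for strongly noetherian algebras, J. Algebra 221 (1999), 579--610.

\bibitem{AM} T. Ashton, A. Mudrov, Representations of quantum conjugacy classes of orthosymplectic groups, arXiv:1502.02392.

\bibitem{BK} E. Backelin, K. Kremnizer, Global quantum differential operators on quantum flag manifolds, theorems of Duflo and Kostant, arXiv:1106.4343.

\bibitem{BV} D. Barbasch, D. Vogan, Primitive ideals and orbital integrals in complex classical groups, Math. Ann. 259 (1982), 153--199; Primitive ideals and orbital integrals in complex exceptional groups, J. Algebra 80 (1983), 350--382.

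\bibitem{BR} S. Baseilhac, P. Roche, Unrestricted quantum moduli algebras, II: Noetherianity and simple fraction rings at roots of 1, SIGMA 20 (2024).

\bibitem{Be} A. Berenstein, Group-like elements in quantum groups, and Feigin's conjecture, arXiv:q-alg/9605016.

\bibitem{BB} W. Borho, J.-L. Brylinski, Differential operators on homogeneous spaces I, Invent. Math. 69 (1982), 437--476.

\bibitem{DK} C. De Concini, V. G. Kac, Representations of quantum groups at roots of 1, Progr. Math. 92, Birkh\"auser, 1990, 471--506.

\bibitem{DKP} C. De Concini, V. G. Kac, C. Procesi, Quantum coadjoint action, J. Amer. Math. Soc. 5 (1992), 151--189.

\bibitem{DP} C. De Concini, C. Procesi, Quantum groups, Lecture Notes in Math. 1565, Springer, 1993, 31--140.

\bibitem{EK} P. Etingof, D. Kazhdan, Quantization of Lie bialgebras VI, Transform. Groups 13 (2008), 527--539.

\bibitem{Gi} V. Ginzburg, Harish-Chandra bimodules for quantized Slodowy slices, Represent. Theory 13 (2009), 236--271.

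\bibitem{Gr} F. Grosshans, Algebraic homogeneous spaces and invariant theory, Lecture Notes in Math. 1673, Springer, 1997.

\bibitem{Ho} R. Hotta, On Joseph's construction of Weyl group representations, T\^ohoku Math. J. 36 (1984), 49--74.

\bibitem{J1} A. Joseph, On the variety of a highest weight module, J. Algebra 88 (1984), 238--278.

\bibitem{J2} A. Joseph, On the associated variety of a primitive ideal, J. Algebra 93 (1985), 509--523.

\bibitem{J3} A. Joseph, Quantum groups and their primitive ideals, Springer, 1995.

\bibitem{JL} A. Joseph, G. Letzter, Verma module annihilators for quantized enveloping algebras, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 493--526.

\bibitem{Lo1} I. Losev, Quantized symplectic actions and W-algebras, J. Amer. Math. Soc. 23 (2010), 35--59.

\bibitem{Lo2} I. Losev, Finite-dimensional representations of W-algebras, Duke Math. J. 159 (2011), 99--143.

\bibitem{LTV} I. Losev, A. Tsymbaliuk, T. Vu, On De Concini--Kac forms of quantum groups, arXiv:2601.06696.

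\bibitem{L1} G. Lusztig, Modular representations and quantum groups, Contemp. Math. 82 (1989), 59--77.

\bibitem{L2} G. Lusztig, On conjugacy classes in a reductive group, Progr. Math. 312, Birkh\"auser, 2015, 333--363.

\bibitem{Ma} H. Matumoto, Whittaker vectors and associated varieties, Invent. Math. 89 (1987), 219--224.

\bibitem{Po} V. L. Popov, Contraction of the actions of reductive algebraic groups, Math. USSR Sb. 58 (1987), 311--335.

\bibitem{Pr} A. Premet, Primitive ideals, non-restricted representations and finite W-algebras, Mosc. Math. J. 7 (2007), 743--762.

\bibitem{S1} A. Sevostyanov, Quantum deformation of Whittaker modules and the Toda lattice, Duke Math. J. 105 (2000), 211--238.

\bibitem{S2} A. Sevostyanov, Conjugacy classes in Weyl groups and q-W algebras, Adv. Math. 228 (2011), 1315--1376.

\bibitem{S3} A. Sevostyanov, Strictly transversal slices to conjugacy classes in algebraic groups, arXiv preprint, 2014.

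\bibitem{Sp} N. Spaltenstein, Classes unipotentes et sous-groupes de Borel, Lecture Notes in Math. 946, Springer, 1982.

\bibitem{Ta} T. Tanisaki, Differential operators on quantized flag manifolds at roots of unity III, arXiv:2006.11491.

\bibitem{Vo} D. Vogan, Associated varieties and unipotent representations, Progr. Math. 101, Birkh\"auser, 1991, 315--388.

\bibitem{Vu} T. Vu, Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category, arXiv:2606.26331.

\end{thebibliography}

\end{document}
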